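\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\LH}{\mathrm{LH}}
\newcommand{\Marg}{\mathrm{Marg}}
\newcommand{\Chk}{\mathsf{Check}}
\newcommand{\eps}{\varepsilon}

\title{Zero Knowledge for Every PCP:\\ Black-Box Compilers for Classical and Quantum Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
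\maketitle

\begin{abstract}
We give a black-box compiler that makes any non-adaptive PCP with perfect completeness perfect zero knowledge, without
adding a single query. For all $q\ge2$ and $\eps>0$, a $q$-query PCP with soundness error $s$ becomes a non-adaptive
$q$-query PCP with perfect completeness and soundness error $s+\eps$. The new alphabet depends only on $q$ and $\eps$,
so every large enough alphabet is preserved too. For query bound $b$, the randomness grows by an additive term
logarithmic in $b$ and in the size of a test. The simulator is exact and runs in strict polynomial time on fair coins.
This answers Open Problem~2 of Gur, O'Connor and Spooner (STOC~2025). Some loss is unavoidable: a black-box compiler
that keeps $q$ queries over an alphabet of size $R$ must lose $R^{-q}-o(1)$ in soundness.

We also compile quantum PCPs. If the quantum PCP conjecture holds, then QMA has polynomial-size proofs whose verifier
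reads $O(\log n)$ classical bits and then measures $O(1)$ qubits, and which are zero knowledge, up to any chosen
inverse-polynomial error, against an adversary who takes \emph{all} the qubits and any fixed polynomial number of
classical bits. Finally, the conjecture is equivalent to the QMA-hardness of the quantum marginal problem with constant
average error.

The main tool is a decoy lemma: a single query that hides a few real questions among many random ones behaves like
several queries to a string fixed in advance.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Making a given PCP zero knowledge}

A PCP \cite{AS98,ALMSS98} is zero knowledge with query bound $b$ if whatever a malicious verifier sees in $b$ queries
can be sampled without the witness \cite{KPT97}. Gur, O'Connor and Spooner \cite{GOS25} constructed such PCPs with
$O(1)$ non-adaptive queries, and left two numbered problems. The first asked for quasilinear length. It was taken up in
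\cite{ZOGS26} and settled for every polynomial $b$ by Park and Fan \cite{PF26}.

Each of these works opens up one particular algebraic PCP and masks its parts. The second problem, which \cite{GOS25}
present as the more ambitious one, asks whether any PCP can be made zero knowledge ``while preserving its parameters'':

\begin{quote}\small
``\emph{Open Problem 2 (PCP to ZK-PCP transformation).} Is there a black-box transformation that imbues a PCP
construction with zero knowledge?''
\end{quote}

\noindent They observe that earlier transformations either introduce adaptivity or give weak zero knowledge, ``and none
preserve query complexity''. They also point to the quantum PCP conjecture as a main reason to study zero-knowledge PCPs.
In the quantum setting there is no construction to open up, so a generic transformation is the only kind available.

\subsection{Our results}

We describe a non-adaptive PCP on a fixed input by a constraint system $\Psi$ with a set $U$ of tests. Each test reads
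$q$ variables and applies a circuit of size at most $S$. The value $\val(\Psi)$ is the largest fraction of tests that one
assignment passes. A black-box compiler sees $\Psi$ only through oracle calls (Section~\ref{sec:defs}).

\begin{theorem}[main theorem]\label{thm:main}
For all $q\ge2$ and $\eps>0$ there are an integer $A$ and a black-box compiler with the following properties, for every
system $\Psi$ of arity $q$ over any alphabet and every $b\ge1$. Hidden constants depend only on $q$ and $\eps$.
\begin{enumerate}[label=(\roman*),nosep]
\item \emph{Verifier.} It makes $q$ non-adaptive queries to a proof over any prescribed alphabet of size at least $A$.
It makes $O(1)$ calls to $\Psi$ and runs in time $\poly(b,S,\log|U|)$.
\item \emph{Completeness and soundness.} Completeness is perfect. Every proof is accepted with probability at most
$\val(\Psi)+\eps$.
\item \emph{Length.} The verifier tosses $\log|U|+O(\log(bS))$ coins, and the proof has length $|U|\cdot(bS)^{O(1)}$.
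\item \emph{Prover.} Given a satisfying assignment, it runs in time polynomial in this length.
\item \emph{Zero knowledge.} One straight-line simulator reproduces exactly the view of every adaptive verifier making
at most $b$ queries. It uses fair coins, makes $O(b)$ calls, and runs in strict time $\poly(b,S,\log|U|)$.
\end{enumerate}
\end{theorem}

\noindent Thus the query count, non-adaptivity, perfect completeness and any alphabet of size at least $A$ are kept
exactly. Because the compiler is local, it also applies to exponentially long PCPs and to systems given by an oracle.
Over bits we lose a constant factor in the query count.

\begin{theorem}[binary compiler]\label{thm:binary}
For all $q\ge1$ and $\eps\in(0,\frac12]$, items (ii), (iv) and (v) above also hold for a compiler whose proof is binary
and has length $|U|\cdot(bS)^{O(1)}$, and whose verifier makes one call to $\Psi$ and $O(q\log(1/\eps))$ non-adaptive
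queries. These two hidden constants are absolute.
\end{theorem}

\noindent One cannot keep both the query count and a small alphabet at no cost in soundness.

\begin{proposition}[informal; see Proposition~\ref{prop:lb}]
A black-box compiler that keeps $q$ queries and an alphabet of size $R$ raises the soundness error of some systems by
$R^{-q}-o(1)$. In particular $A\ge\eps^{-1/q}$ in Theorem~\ref{thm:main}.
\end{proposition}

\paragraph{Quantum PCPs.} Let $\LH(k,\gamma)$ be the $k$-local Hamiltonian problem with relative promise gap $\gamma$.
The quantum PCP conjecture says that it is QMA-hard for some constants $k$ and $\gamma>0$ \cite{AAV13}. We take hardness
to mean hardness under Karp reductions.

\begin{theorem}[quantum compiler]\label{thm:quantum}
Fix $k$. For all $b\ge1$ and $\gamma,\eps\in(0,1)$, instances of $\LH(k,\gamma)$ of size $n$ have proofs of size
$\poly(n,b,1/\gamma,1/\eps)$, consisting of a classical and a quantum part, with the following properties.
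\begin{enumerate}[label=(\roman*),nosep]
\item The verifier adaptively reads $O(\log(nb/\gamma\eps))$ classical bits and then measures at most $k+1$ qubits.
Completeness exceeds soundness by $\Omega(\gamma)$.
\item The prover is efficient, given polynomially many copies of a low-energy state.
\item An efficient straight-line simulator reproduces, within trace distance $\eps$, the output of every adversary who
receives the whole quantum part and makes $b$ adaptive classical queries to the classical part.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:qma}
For every polynomial $b$ and inverse polynomial $\eps$, every problem in QMA has polynomial-size proofs with completeness
$\frac23$, soundness error $\frac13$ and the zero knowledge of item~(iii). The verifier reads $p(n)\log(nb/\eps)$ bits
and qubits, for a polynomial $p$ that does not depend on $b$ or $\eps$. If the quantum PCP conjecture holds, it reads
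$O(\log n)$ bits and $O(1)$ qubits.
\end{corollary}

If only the honest verifier's views have to be simulated, we can keep the verifier non-adaptive with $O(1)$ queries and
make the simulation exact. This is best phrased through the quantum marginal problem, also called consistency of local
density matrices. An instance of $\Marg(k,\gamma)$ lists density matrices on sets of at most $k$ qubits. It is a YES
instance if some state has exactly these marginals. It is a NO instance if the marginals of every state are at average
trace distance at least $\gamma$ from them.

\begin{theorem}[the marginal problem]\label{thm:marg}
For every $k$ there are $k'$ and $c>0$ such that $\LH(k,\gamma)$ Karp-reduces to $\Marg(k',c\gamma)$ for every
$\gamma\ge1/\poly(n)$. Conversely, $\Marg$ with constant parameters Karp-reduces to $\LH$ with constant parameters.
Hence the quantum PCP conjecture holds if and only if $\Marg(k,\gamma)$ is QMA-hard for some constants $k$ and
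$\gamma>0$.
\end{theorem}

\subsection{Comparison with previous work}

\begin{table}[ht]\centering\small
\begin{tabular}{lllll}\toprule
work & generic & honest verifier & query count kept & guarantee\\\midrule
\cite{KPT97,IW14} & yes & adaptive & no & statistical\\
\cite{IWY16} & yes & non-adaptive & no & witness indistinguishable\\
\cite{HVW22} & yes & non-adaptive & no & $b$ quadratic in honest queries\\
\cite{GOS25,ZOGS26,PF26} & no & non-adaptive & --- & perfect\\
Theorem~\ref{thm:main} & yes & non-adaptive & exactly & perfect\\\bottomrule
\end{tabular}
\caption{Classical zero-knowledge PCPs. ``Generic'' means that a given PCP is transformed.}
\end{table}

\noindent For NP one can always discard the given PCP and invoke \cite{GOS25} or \cite{PF26}. That reads the whole
instance and produces a verifier with its own query count. Theorem~\ref{thm:main} is a reduction from the given system,
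test by test.

On the quantum side, Liu \cite{Liu06} proved the marginal problem QMA-hard under Turing reductions, and Broadbent and
Grilo \cite{BG20} under Karp reductions, both with inverse-polynomial error. Theorem~\ref{thm:marg} preserves the gap up
to a constant factor. The closest work is that of Chen and Movassagh \cite{CM22}, who derive from the quantum PCP
conjecture a simulatable verifier that reads $O(\log n)$ qubits. Theorem~\ref{thm:marg} has constant locality, for the
honest verifier's views. Theorem~\ref{thm:quantum} tolerates adversaries who read exponentially more than the honest
verifier.

\subsection{Why new ideas were needed}

The natural plan is to commit to each symbol and to prove, for each test, that the committed symbols pass it. This gives
Theorem~\ref{thm:binary}. But a commitment that hides its content from $b$ queries can only be checked statistically,
by reading it in many places, and the proof for the test must be read as well. With exactly $q$ queries, each commitment
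is touched once. No query is left to test that its table is consistent, and none is left for the proof. Each query
must therefore carry the proofs for several tests, and this lets a cheating prover adapt the committed value to those
tests. We remove both difficulties with random decoys.

For quantum proofs the same plan fails at the start. A qubit that is well hidden in a code cannot be copied into the
proofs for several non-commuting tests. We leave the qubits unencoded and hide instead which qubit is which.

\subsection{Limitations and open questions}

\begin{itemize}[nosep]
\item \emph{Length.} The overhead is a factor $\poly(b,S)$, so we do not recover the additive length of \cite{PF26}.
The simulator is efficient only when $b$ is polynomial.
\item \emph{Soundness.} In Theorem~\ref{thm:main}, $\eps$ is a constant and $A$ is very large. The form of the
verifier's predicate is not preserved.
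\item \emph{Quantum proofs.} The verifier of Theorem~\ref{thm:quantum} is adaptive, and at polynomial length its
simulation error is inverse polynomial, not negligible. We do not prove the quantum PCP conjecture.
\end{itemize}

\paragraph{Open questions.} (i)~Can a $q$-query compiler have additive overhead in length? (ii)~Can $\eps$ be inverse
polynomial with an alphabet of polynomial size? (iii)~Can the verifier of Theorem~\ref{thm:quantum} be non-adaptive?

\subsection{Organisation}

Section~\ref{sec:overview} outlines the proofs and Section~\ref{sec:defs} gives definitions. Section~\ref{sec:main}
proves Theorems~\ref{thm:main} and~\ref{thm:binary} from the decoy lemma, which Section~\ref{sec:decoy} proves.
Sections~\ref{sec:quantum} and~\ref{sec:marg} prove the quantum results. Section~\ref{sec:related} gives credits, and
Appendix~\ref{app:lb} proves the lower bound.

\section{Technical overview}\label{sec:overview}

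\subsection{Proofs about commitments}

A commitment is a Shamir sharing. To prove that committed values satisfy a circuit, we share every wire and extend each
sharing to a symmetric bivariate polynomial. For each row of these polynomials we add an ordinary PCP of proximity,
showing that the row has low degree and satisfies the gate equations. Every bit written depends on one row, and few rows
reveal nothing. The bivariate low-degree test gives constant soundness, whatever the query bound.

\subsection{Folding into $q$ queries}

A query to the new proof names a variable, a bundle of tests that contain it, and a long tuple of positions in the
corresponding commitment and proofs. A few positions are real and the rest are decoys. By the decoy lemma, the real
positions are answered as if from a random string chosen before they were known. So each query acts as an oracle, and
oracles from different queries can be compared.

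The string may still depend on the bundle. However, the value it commits to must match a value held by another query,
which knows nothing about this bundle beyond the real test. So the value must have noticeable probability given that
test. There are few such values, whatever the alphabet. Bundles are neighbourhoods in an expander, so the probabilities
of these few values hardly depend on the test. This yields one assignment to $\Psi$ and the bound $\val(\Psi)+\eps$.

\subsection{Scrambling quantum proofs}

The prover takes many copies of a low-energy state, shuffles all their qubits, and rotates each one at random. A table
lists the scrambled terms of all copies in a secret order, and a committed key certifies the table. Entries from
distinct copies look like random disjoint Pauli operators with one public bias. Few queries rarely meet a copy twice.

For the marginal problem the positions must be public, so each term's own expectation would leak. We secretly replace
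half of the copies by product states that cancel the dependence on that expectation.

\section{Definitions}\label{sec:defs}

We write $\delta(\cdot,\cdot)$ for relative Hamming distance and $\mathrm{TV}$ for total variation distance. Trace
distance is half the trace norm. Logarithms are binary. The letters $n$ and $m$ are local to each section.

\subsection{Constraint systems and compilers}

\begin{definition}[constraint system]
A system $\Psi$ of arity $q$ has variables over $\{0,1\}^a$ and a set $U$ of tests. A test $u$ consists of distinct
variables $i_1,\dots,i_q$ and a NAND circuit $D_u$ on their bits, with at most $S\ge2$ wires. We write $U_i$ for the set
of tests that contain $i$, and assume that it is non-empty. A \emph{test call} returns the variables and circuit of $u$.
An \emph{incidence call} returns $|U_i|$, the $j$-th element of $U_i$, or the rank of $u$ in $U_i$.
\end{definition}

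\noindent A non-adaptive PCP with perfect completeness and soundness error $s$ gives a system with one test per coin
sequence. It has value $1$ on YES instances and at most $s$ on NO instances. Repeated variables in a test can be replaced
by dummies, and other alphabets can be embedded in bit strings. For polynomial-size PCPs both kinds of call are answered
by enumeration. The verifier of Theorem~\ref{thm:binary} needs only a test call.

\begin{definition}[black-box compiler]
A compiler consists of a prover, a verifier and a simulator. Each is given $b,S,a,|U|$ and may make calls to $\Psi$. The
set of positions of the new proof does not depend on the circuits $D_u$, except through $S$. The prover is also given a
satisfying assignment. The compiler is \emph{perfect zero knowledge with query bound $b$} if, for every $\Psi$, every
satisfying assignment and every adaptive $V^*$ making at most $b$ queries, the simulator, running $V^*$ once, answers its
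queries with exactly the law of the honest proof. The time and coins of $V^*$ are not charged to the simulator.
\end{definition}

\noindent We let verifiers draw uniformly from finite sets. Replacing each draw by a slightly longer string of fair coins,
reduced modulo the size of the set, keeps perfect completeness and changes soundness by as little as we wish.

An instance of $\LH(k,\gamma)$ is an average $H_0$ of terms $0\preceq h\preceq I$, each on $k$ qubits, and a threshold
$a_0\in[0,1]$. The least eigenvalue is at most $a_0$ on YES instances and at least $a_0+\gamma$ on NO instances. The
adversary in Theorem~\ref{thm:quantum} is any quantum algorithm whose auxiliary input is independent of the prover's
copies and coins.

\subsection{Results that we use}

\begin{enumerate}[label=(T\arabic*)]
\item \emph{Codes} \cite{Jus72}. There are explicit linear binary codes $\Enc$ for all message lengths, with constant
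rate and relative distance at least an absolute $\delta_1>0$.
\item \emph{PCPs of proximity} \cite{BGHSV06}, \cite[\S9]{Din07}, \cite{GM20}. There are absolute constants $Q$ and
$\gamma_1\in(0,1]$ and a polynomial-time algorithm that maps a satisfiable circuit $C$ to a list of tests, each reading
$Q$ bits of an input $z$ and a proof $\tau$. If $C(z)=1$, a $\tau$ passing all tests is computable in polynomial time.
For all $z,\tau$, the fraction of failed tests is at least $\gamma_1\,\delta(z,C^{-1}(1))$.
\item \emph{Bivariate test} \cite{PS94}, \cite[Lemma~6.13]{BS08}. Let $E$ be a finite subset of a field and
$d\le|E|/8$. Suppose that the rows of a function $Z$ on $E\times E$ are on average $\eta$-close to polynomials of degree
at most $d$, and so are the columns. Then $Z$ is $256\eta$-close to a polynomial of degree at most $d$ in each variable.
This also holds for tuples of functions, by viewing a tuple as an element of an extension field.
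\item \emph{Expanders} \cite{RVW02,Gol19}. For each $\lambda>0$ there is $T$ such that for every $n$ there is a
$T$-regular undirected multigraph on $n$ vertices whose non-trivial normalised eigenvalues are at most $\lambda$ in
absolute value, with neighbours computable in time $\poly(\log n)$.
\end{enumerate}

\section{The construction and the main theorem}\label{sec:main}

\subsection{Commitments and proofs}

Fix a privacy parameter $t\ge1$. Let $\F$ be the smallest field of characteristic two with $|\F|>16t$. Put
$E=\F\setminus\{0\}$ and $d=2t$, so that $d\le|E|/8$.

\paragraph{Commitments.} Let $f$ be an $a$-tuple of polynomials of degree at most $d$ with $f(0)\in\{0,1\}^a$. The string
$(\Enc(f(x)))_{x\in E}\in\{0,1\}^N$ is a \emph{commitment to} $f(0)$. Distinct commitments are at distance at least
$\delta_0:=\frac78\delta_1$. For any $c\in\{0,1\}^N$, let $\Dec(c)$ be the message of a nearest commitment, with ties
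broken in a fixed way. An \emph{honest} commitment uses independent uniform polynomials of degree at most $t$ with the
prescribed values at $0$. We call $f(x)$ its \emph{share} at $x$.

\paragraph{Proofs.} Let $c_1,\dots,c_q$ be honest commitments whose messages satisfy a circuit $D$. Each input wire $g$
has a polynomial $f_g$ from its commitment. Give every other wire $g$ a fresh uniform polynomial $f_g$ of degree at most
$t$ whose value at $0$ is the value of the wire. The following equations define polynomials $h$ of degree below $2t$, a
separate one for each equation:
\begin{equation}\label{eq:gates}
\begin{aligned}
f_g^2+f_g&=Xh&&\text{for each input wire }g,\\
f_gf_{g'}+f_{g''}+1&=Xh&&\text{for each gate }g''=\mathrm{NAND}(g,g'),\\
f_g+1&=Xh&&\text{for the output wire }g.
\end{aligned}
\end{equation}
Let $p$ be the tuple of all these polynomials $f_g$ and $h$. A vector of field elements, indexed like $p$, is \emph{valid
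at $x$} if it satisfies \eqref{eq:gates} with $X=x$. For $x\in E$, any values of the $f$-coordinates extend uniquely to a
valid vector.

Choose $G(X,Y)$ uniformly among the tuples of symmetric polynomials of degree at most $d$ in each variable with
$G(X,0)=p(X)$. The \emph{row} at $x$ is $R_x=G(x,\cdot)$. The proof $\Pi$ consists of:
\begin{enumerate}[nosep]
\item a \emph{copy} $c'_j$ of each $c_j$;
\item one block $z_{x,y}=z_{y,x}=\Enc(G(x,y))$ for each unordered pair $x,y\in E$, including $x=y$;
\item for each $x\in E$, a proof from (T2) that $C_x(I_x)=1$.
\end{enumerate}
Here $I_x$ has $q+1$ parts: the $x$-th block of each $c'_j$, and the string $(z_{x,y})_{y\in E}$. Each part is repeated so
that all have the same length. The circuit $C_x$ accepts exactly the strings of this form that come from some tuple $R$
of polynomials of degree at most $d$ with $R(0)$ valid at $x$. That is, the last part encodes $(R(y))_{y\in E}$, and part
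$j$ encodes the coordinates of $R(0)$ for the wires of the $j$-th input. This circuit is satisfiable and has size
$\poly(t,S)$. We pad all proofs for circuits of size at most $S$ to one length, which is $\poly(t,S)$.

A \emph{local test} of $\Pi$ is a random test from (T2) for a uniform $x\in E$. It reads $Q$ bits, and it always accepts
an honest proof.

\begin{lemma}[soundness]\label{lem:sound}
There is an absolute $\gamma_0>0$ with the following property. If a string $\Pi$ fails a local test with probability at
most $\gamma_0/q$, then there are commitments $\hat c_1,\dots,\hat c_q$ whose messages satisfy $D$ and such that
$\delta(c'_j,\hat c_j)\le\delta_0/8$ for all $j$.
\end{lemma}

\begin{proof}
For each $x$, let $R_x$ be the tuple behind an input accepted by $C_x$ that is nearest to $I_x$. By (T2), the sum of the
distances of the $q+1$ parts is at most $\eta:=2\gamma_0/\gamma_1$ on average over $x$.

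Let $Z(x,y)$ be the message of a codeword nearest to $z_{x,y}$; this is a symmetric function. If $Z(x,y)\ne R_x(y)$,
then $z_{x,y}$ is $\delta_1/2$-far from $\Enc(R_x(y))$. So this happens for at most a fraction $\eta':=2\eta/\delta_1$ of
the pairs. By symmetry and (T3), $Z$ is $256\eta'$-close to a tuple $G$ of degree at most $d$ in each variable. Call $x$
bad if $R_x\ne G(x,\cdot)$. For bad $x$ these two differ on at least $\frac78$ of $E$. Hence at most a fraction
$\frac87\cdot257\eta'\le300\eta'$ of the points are bad. Choose $\gamma_0$ so that $\eta+300\eta'\le\delta_0/8$.

Put $p=G(X,0)$. If $x$ is not bad, then $p(x)=R_x(0)$ is valid at $x$. So each equation in \eqref{eq:gates} holds for $p$
on more than half of $E$. Its degree is at most $2d\le|E|/4$, so it holds identically. Setting $X=0$ shows that the input
values are bits and satisfy $D$. Let $\hat c_j$ be the commitment given by the coordinates of $p$ for the $j$-th input.
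Then $\delta(c'_j,\hat c_j)\le\eta+300\eta'$.
\end{proof}

\begin{lemma}[simulation]\label{lem:sim}
Take any family of independent honest commitments, and any family of honest proofs, each about distinct commitments from
the family. Any $t$ adaptive bit queries to these strings can be simulated exactly, on fair coins and in strict time
$\poly(t,S)$ apart from handling addresses. The simulator needs to know only, for each proof that is queried, its circuit
and the names of its commitments.
\end{lemma}

\begin{proof}
Each bit of a commitment is an efficient function of one share. Each bit of a proof is an efficient function of one row.
The simulator stores the shares and rows that it has drawn. It draws a new share uniformly. To draw a new row at $x$, it
first obtains the shares at $x$ of the commitments involved. It draws $f_g(x)$ uniformly for the other wires and solves
\eqref{eq:gates} for $p(x)$. Then it draws $R_x$ uniformly among the tuples of degree at most $d$ that satisfy
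$R_x(0)=p(x)$ and $R_x(y)=R_y(x)$ for the earlier rows $R_y$ of this proof. As $|\F|$ is a power of two, fair coins
suffice.

The next share or row requested is determined by the verifier's coins and the earlier answers. So it is enough to show
that every fixed sequence of shares and rows, at a set $W_0\subseteq E$ of at most $t$ points, has the same law in both
experiments.

In the honest strings, the values on $W_0$ of all wire polynomials are independent and uniform, since each polynomial has
degree at most $t$ and only its value at $0$ is fixed. Now condition on all wire polynomials, and fix one proof. Choose
$W\supseteq W_0\cup\{0\}$ of size $d+1$. By interpolation, each coordinate of $G$ is a symmetric $W\times W$ matrix. Its
row and column at $0$ are given by $p$, and its other entries are independent and uniform up to symmetry. Hence the rows
of $G$ at any subset of $W_0$ are uniform subject to $R_x(0)=p(x)$ and $R_x(y)=R_y(x)$, independently for different
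proofs. The simulator samples exactly this law, one row at a time.
\end{proof}

\subsection{The binary compiler}

Given a circuit $D$ and strings $c_1,\dots,c_q,\Pi$, the procedure $\Chk_\eps$ runs
$\lceil(q/\gamma_0)\ln(1/\eps)\rceil$ local tests of $\Pi$. It also compares each $c_j$ with its copy $c'_j$ at
$\lceil(8/\delta_0)\ln(1/\eps)\rceil$ uniform positions. It is non-adaptive, and its number of queries,
$O(q\log(1/\eps))$, does not depend on $t$.

\begin{lemma}\label{lem:check}
$\Chk_\eps$ always accepts honest strings. If $D(\Dec(c_1),\dots,\Dec(c_q))=0$, it accepts with probability at most
$\eps$.
\end{lemma}

\begin{proof}
The first claim is clear. For the second we may assume that a local test fails with probability at most $\gamma_0/q$.
Take $\hat c_j$ from Lemma~\ref{lem:sound}. For some $j$ we have $\Dec(c_j)\ne\Dec(\hat c_j)$, so
$\delta(c_j,\hat c_j)\ge\delta_0/2$ and $\delta(c_j,c'_j)\ge3\delta_0/8$. The comparisons miss this with probability at
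most $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:binary}]
Take $t=b$. The prover writes a commitment $c_i$ for each variable and a proof $\Pi_u$ for each test. The verifier draws
$u$ and runs $\Chk_{\eps/2}$, leaving $\eps/2$ for the passage to fair coins. The assignment $i\mapsto\Dec(c_i)$ passes at
most a fraction $\val(\Psi)$ of the tests, so Lemma~\ref{lem:check} gives soundness. Lemma~\ref{lem:sim} gives zero
knowledge.
\end{proof}

\subsection{The decoy lemma (statement as used)}

Let $\mu$ be a distribution on a finite set $\Omega$, and let $\Phi:\Omega^K\to\{0,1\}^K$. For $x\in\Omega^r$, place
$x_1,\dots,x_r$ at uniformly random distinct coordinates, and fill the other coordinates independently from $\mu$. Let
$\mathsf{Real}(x)$ be the law of the $r$ bits that $\Phi$ outputs at the coordinates of $x$. For a distribution
$\mathcal G$ on functions $g:\Omega\to[0,1]$, let $\mathsf{Ideal}(x)$ be the law obtained by drawing $g$ from
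$\mathcal G$ and then tossing independent coins with means $g(x_1),\dots,g(x_r)$.

\begin{lemma}[decoy lemma; proved in Section~\ref{sec:decoy}]\label{lem:decoy}
For all $m\ge1$ and $\eta>0$ there is $K\ge m$ such that for all $\Omega$, $\mu$ and $\Phi$ there is a distribution
$\mathcal G$ with the following property. If $r\le m$ and $x_1,\dots,x_r$ are independent, each with a law bounded
pointwise by $C\mu$, then
\[\E_x\,\mathrm{TV}(\mathsf{Real}(x),\mathsf{Ideal}(x))\le C^m\eta.\]
\end{lemma}

\subsection{The $q$-query compiler}

\paragraph{Parameters.} Put $\theta=\eps/(5q)$ and $\lambda=\eps\sqrt\theta/(5q)$, and take $T$ from (T4). Choose $n$ with
\[e^{-n\gamma_0/(2qQ)}+(q+1)e^{-n\delta_0/16}\le\eps/5.\]
Put $m=(q+2)n$, $C=1+T(q+1)$ and $\eta=\eps/(5qC^m)$, and take $K$ from Lemma~\ref{lem:decoy}. Finally put $B=K+TnQ$,
$A=2^B$ and $t=bB$. All of these except $t$ depend only on $q$ and $\eps$.

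\paragraph{Bundles and items.} The prover first forms the commitments $c_i$ and proofs $\Pi_u$ as before. Put the
expander of (T4) on each set $U_i$. For $w\in U_i$, the \emph{bundle} of $(i,w)$ is the set of neighbours of $w$. An
\emph{item} of $(i,w)$ is a position $p\in[N]$ of $c_i$, or a position of $\Pi_v$ for a test $v$ in the bundle. We write
$(v,j,p)$ for position $p$ of the $j$-th copy in $\Pi_v$. Let $\mu_{i,w}$ be the uniform mixture of the following
distributions on items:
\begin{itemize}[nosep]
\item a uniform $p\in[N]$;
\item for each $v$ in the bundle and each $j\in[q]$, the item $(v,j,p)$ for a uniform $p$;
\item for each $v$ in the bundle, a uniform one among the $Q$ positions of a random local test of $\Pi_v$.
\end{itemize}
Each of these distributions is at most $C\mu_{i,w}$.

\paragraph{The proof.} A position of the new proof is a tuple $(i,w,\vec x,\vec y)$. Here $\vec x$ is a sequence of $K$
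items of $(i,w)$, and $\vec y$ lists $n$ local tests of $\Pi_v$ for each $v$ in the bundle. The symbol at this position
consists of the $K$ bits at the items and the $Q$ bits read by each listed test. It has at most $B$ bits. We embed these
symbols in the prescribed alphabet and read any other symbol as a default value. Local tests are indexed by a range that
depends only on $t$ and $S$, and unused positions hold the default value.

\paragraph{The verifier.} Draw a uniform test $u$, with variables $i_1,\dots,i_q$. For each $j$, draw a uniform neighbour
$w_j$ of $u$ in the expander on $U_{i_j}$, so that $u$ lies in the bundle of $(i_j,w_j)$. Draw all local tests in
$\vec y_j$ independently at random. Then create \emph{real items} as follows, with independent choices throughout.
\begin{enumerate}[label=(\alph*),nosep]
\item For each of the $n$ local tests of $\Pi_u$ listed in $\vec y_1$, give a uniform one of its $Q$ positions to
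query~$2$.
\item For each $j\ne2$, repeat $n$ times: draw $p\in[N]$, give $p$ to query $j$, and give $(u,j,p)$ to query~$2$.
\item Repeat $n$ times: draw $p$, and give $(u,2,p)$ to queries $1$ and $2$.
\item Repeat $n$ times: draw $p$, give $(u,2,p)$ to query $1$, and give $p$ to query~$2$.
\end{enumerate}
Each query receives at most $m$ real items. Form $\vec x_j$ by placing them at random distinct coordinates and filling the
other coordinates independently from $\mu_{i_j,w_j}$. Query the $q$ positions $(i_j,w_j,\vec x_j,\vec y_j)$. Accept if all
of the following hold:
\begin{itemize}[nosep]
\item the $n$ local tests in (a) accept the bits that answer $1$ gives for them;
\item each item in (a) gets from answer $2$ the bit that answer $1$ gives for it in that test;
\item each pair of items in (b), (c) and (d) gets two equal bits.
\end{itemize}

\subsection{Proof of the main theorem}

Completeness is clear. The pair $(i,w)$ takes $q|U|$ values, and the rest of a position takes $(bS)^{O(1)}$ values. This
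gives the length. After $u$, the verifier makes $O(1)$ draws from sets of size $\poly(b,S)$, and it needs only the tests
in $q$ bundles. This gives items (i), (iii) and (iv). Any $b$ symbols consist of at most $bB=t$ bits of the commitments
and proofs, so Lemma~\ref{lem:sim} gives item~(v).

It remains to prove soundness. Fix an arbitrary proof.

\paragraph{1. An ideal experiment.} For each $(i,w,\vec y)$, apply Lemma~\ref{lem:decoy} to $\mu_{i,w}$ and to the map
that sends $\vec x$ to the first $K$ bits of the symbol at $(i,w,\vec x,\vec y)$. Call the resulting distribution
$\mathcal G_{i,w,\vec y}$.

In the ideal experiment, $u$, the $w_j$, the $\vec y_j$ and the real items are drawn as by the verifier. Then functions
$g_j$ are drawn independently from $\mathcal G_{i_j,w_j,\vec y_j}$. Each real item $x$ of query $j$ is answered by a
fresh coin with mean $g_j(x)$. The bits that answer $1$ gives for its listed tests are drawn from their true conditional
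law, given $u$, $w_1$, $\vec y_1$, the real items of query $1$ and the answers to these items. If the condition has
probability zero, they are fixed arbitrarily.

Given $u$, $w_j$ and $\vec y_j$, the real items of query $j$ are independent, and each has a law bounded by
$C\mu_{i_j,w_j}$. For the items in (a) this holds because they come from $\vec y_1$ and go to query $2$. Moreover, given
$u$, all $w_j$ and $\vec y_j$, and all real items, the $q$ answers are independent in both experiments. So by
Lemma~\ref{lem:decoy} the two acceptance probabilities differ by at most $qC^m\eta=\eps/5$. From now on we work in the
ideal experiment.

\paragraph{2. Accepted runs are good.} Round each $g_j$ to a Boolean function, with value $1$ where $g_j\ge\frac12$.
Define the following strings.
\begin{itemize}[nosep]
\item $c_j$ is the rounding of $g_j$ on $[N]$.
\item $\Pi$ is the rounding of $g_2$ on the positions of $\Pi_u$, and $c'_1,\dots,c'_q$ are its copies.
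\item $c''$ is the rounding of $g_1$ on the items $(u,2,p)$.
\end{itemize}
Call the run \emph{good} if $\Pi$ fails a local test with probability at most $\gamma_0/q$, and the distances
$\delta(c_j,c'_j)$ for $j\ne2$, $\delta(c'',c'_2)$ and $\delta(c_2,c'')$ are all at most $\delta_0/8$.

Two independent coins whose means have different roundings disagree with probability at least $\frac12$. The positions
drawn in (b), (c) and (d) are independent of the $g_j$. So if one of the $q+1$ distances is too large, its $n$ comparisons
all pass with probability at most $e^{-n\delta_0/16}$.

Next fix $u$ and $g_2$, and suppose that $\Pi$ fails a local test with probability $\rho>\gamma_0/q$. The $n$ tests in (a)
are independent of $g_2$. Condition on these tests and on answer $1$. The choices of positions in (a) and the coins of
query $2$ are still fresh. If a test rejects $\Pi$ but accepts the bits in answer $1$, those bits differ from $\Pi$ in one
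of its $Q$ positions. The verifier then rejects with probability at least $1/(2Q)$, independently for each such test.
Averaging over the tests, it accepts with probability at most $(1-\rho/2Q)^n$.

By the choice of $n$, the run is accepted and not good with probability at most $\eps/5$.

\paragraph{3. Labels.} Put $a_j=\Dec(c_j)$. In a good run, take $\hat c_1,\dots,\hat c_q$ from Lemma~\ref{lem:sound}. The
strings $c_j$ and $c'_j$ are within $3\delta_0/8<\delta_0/2$ of $\hat c_j$, and $c''$ is within this distance of
$\hat c_2$. Hence
\begin{equation}\label{eq:labels}
D_u(a_1,\dots,a_q)=1,\qquad a_j=\Dec(c'_j)\ \ (j\ne2),\qquad a_2=\Dec(c'').
\end{equation}
Given $u$, the functions $g_1,\dots,g_q$ are independent. Given also $w_j$, the law of $a_j$ is a distribution
$p_{i_j,w_j}$ that depends only on the pair $(i_j,w_j)$. So given $u$ the labels are independent, and $a_j$ has law
$p^u_{i_j}$, where $p^u_i$ is the average of $p_{i,w}$ over the neighbours $w$ of $u$.

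Call $a_j$ \emph{popular} if $p^u_{i_j}(a_j)\ge\theta$. In \eqref{eq:labels}, each $a_j$ is equated with a function of $u$
and of $g_{j'}$ for some $j'\ne j$. Given $u$, that function is independent of $a_j$. So the run is good and $a_j$ is
unpopular with probability at most $\theta$. Over all $j$ this contributes $q\theta=\eps/5$.

\paragraph{4. One assignment.} Let $\bar p_i$ be the average of $p_{i,w}$ over all $w\in U_i$. Applying the eigenvalue
bound to each coordinate gives
\[\E_{u\in U_i}\|p^u_i-\bar p_i\|_2^2\le\lambda^2\,\E_{w\in U_i}\|p_{i,w}\|_2^2\le\lambda^2.\]
Fix $u$. For each $j$ there are at most $1/\theta$ popular labels. On them, the $\ell_1$ distance between $p^u_{i_j}$ and
$\bar p_{i_j}$ is at most $\theta^{-1/2}\|p^u_{i_j}-\bar p_{i_j}\|_2$. Replacing the factors of the product law one at a
time, we get
\[\Pr[\text{all labels are popular and satisfy }D_u\mid u]\le
\Pr_{a_j\sim\bar p_{i_j}}[D_u(a_1,\dots,a_q)=1]+\theta^{-1/2}\sum_j\|p^u_{i_j}-\bar p_{i_j}\|_2 .\]
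Average over $u$. The first term becomes the expected value of the assignment that draws each variable $i$ independently
from $\bar p_i$. This is at most $\val(\Psi)$. Since $\sum_i|U_i|=q|U|$, the second term averages to at most
$q\lambda/\sqrt\theta=\eps/5$.

In total the verifier accepts with probability at most $\val(\Psi)+4\eps/5$. The remaining $\eps/5$ pays for fair coins.
\qed

\section{The decoy lemma}\label{sec:decoy}

\begin{proof}[Proof of Lemma~\ref{lem:decoy}]
Let $J$ be a large integer and $K\ge2mJ$. Draw a tuple from $\mu^K$, pair each entry with the bit that $\Phi$ outputs at
its coordinate, and list the pairs in uniformly random order as $Z_l=(X_l,Y_l)$. The sequence $Z_1,\dots,Z_K$ is
exchangeable, and the $X_l$ are independent with law $\mu$. Any $r$ of the pairs have the joint law of $x\sim\mu^r$ and
$\mathsf{Real}(x)$.

Write $H$ for Shannon entropy. By independence of the $X_l$,
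\[\sum_{l>j}I(X_l;Z_{\le j})\le I(X_{>j};Z_{\le j})\le H(Y_{\le j})\le j.\]
The terms on the left are equal, so
\begin{equation}\label{eq:info}
I(X_{j+1};Z_{\le j})\le j/(K-j).
\end{equation}
Put $h_j=H(Z_{j+1}\mid Z_{\le j})$. By exchangeability $h_j$ is non-increasing. We have $h_0\le H(\mu)+1$, and
\eqref{eq:info} gives $h_{mJ}\ge H(\mu)-1$. Hence some $j\in\{0,m,\dots,(J-1)m\}$ has $h_j-h_{j+m}\le2/J$.

Put $\Lambda=Z_{\le j}$. Let $\nu_\Lambda$ be the law of $Z_{j+1}$ given $\Lambda$, and let $\mu_\Lambda$ be its first
marginal. The expected relative entropy of the law of $(Z_{j+1},\dots,Z_{j+m})$ given $\Lambda$, with respect to
$\nu_\Lambda^m$, equals
\[mh_j-\sum_{l<m}h_{j+l}\le2m/J.\]
By \eqref{eq:info}, the expected relative entropy of $\mu_\Lambda$ with respect to $\mu$ is at most $2mJ/K$.

Let $g_\Lambda(x)$ be the probability under $\nu_\Lambda$ that the bit is $1$ given the entry $x$, or $0$ if
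$\mu_\Lambda(x)=0$. Let $\mathcal G$ be the law of $g_\Lambda$. First replace the $m$ pairs by independent samples from
$\nu_\Lambda$. Then replace $\mu_\Lambda$ by $\mu$ in each sample. The result is the joint law of $x\sim\mu^m$ and
$\mathsf{Ideal}(x)$. By Pinsker's and Jensen's inequalities, the total variation incurred is at most
\[\sqrt{2m/J}+m\sqrt{2mJ/K}.\]
Choose $J$, and then $K$, so that this is at most $\eta$. Passing to the first $r$ pairs, we obtain
$\E_{x\sim\mu^r}\mathrm{TV}(\mathsf{Real}(x),\mathsf{Ideal}(x))\le\eta$. The law of $x$ in the statement is at most
$C^m\mu^r$, which proves the lemma.
\end{proof}

\section{Zero knowledge for quantum PCPs}\label{sec:quantum}

\subsection{A normal form}

A \emph{Pauli system} is a list $P_1,\dots,P_m$ of signed Pauli strings on $n$ qubits, each of weight exactly $k$. Write
$H=\frac1m\sum_uP_u$.

\begin{lemma}\label{lem:pauli}
Fix $k_0$, and let $k\in\{k_0,k_0+1\}$ be odd. An instance of $\LH(k_0,\gamma')$ can be mapped, in time polynomial in its
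size and $1/\gamma'$, to a Pauli system and numbers $\alpha\in(0,1)$ and $\gamma=\Omega(\gamma')$ such that the following
holds. On YES instances, a low-energy state with zeros appended gives a state $\rho$ with $\Tr(H\rho)\ge\alpha$. On NO
instances, $H\preceq(\alpha-\gamma)I$.
\end{lemma}

\begin{proof}
Expand each term as $\sum_Pc_PP$, where $|c_P|\le1$. Let $J=\lceil4^{k_0+1}/\gamma'\rceil$. For each term and each
$P\ne I$, list $2J$ signed copies of $P$ whose average sign is within $1/J$ of $-c_P$. The average $H_1$ of this list is
within $1/J$ in norm of $(cI-H_0)/(4^{k_0}-1)$, where $c$ is the average of the coefficients $c_I$. So its largest
eigenvalue $v_1$ separates YES from NO instances, with a threshold in $(-1,1)$ and gap at least $\gamma'/(2\cdot4^{k_0})$.
As $H_1$ is traceless, $v_1\ge0$.

Add $k+1$ ancillas, and pad each string to weight $k$ with $Z$ operators on ancillas. Also include the $k+1$ products of
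$Z$ over all ancillas but one, each as many times as the list is long. All strings commute with every ancilla $Z$. If
every ancilla has value $+1$, the largest eigenvalue is $(v_1+k+1)/(k+2)$. Otherwise one of the new products is $-1$,
because $k$ is odd, and the largest eigenvalue is at most $k/(k+2)$. The lemma follows.
\end{proof}

\subsection{The construction}

Fix such a system. Put $M=\lceil b^2/\eps\rceil$ and $\xi=\min(\gamma,\eps/b)/16$. Write $P_u^{(j)}$ for $P_u$ acting on
the $j$-th of $M$ registers of $n$ qubits.

\paragraph{Keys.} A \emph{key} consists of a bijection $\sigma:[Mm]\to[M]\times[m]$, a one-qubit Clifford gate for each of
the $Mn$ qubits, and a permutation of these qubits. Let $W$ be the unitary that applies the gates and then the
permutation. \emph{Entry} $e$ of the key is the signed Pauli string $WP^{(j)}_uW^\dagger$, where $(j,u)=\sigma(e)$. It is
written as $k$ positions in increasing order, $k$ letters and a sign.

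\paragraph{The prover.} From extra copies of $\rho$, compute an estimate $\hat v$ of $\Tr(H\rho)$ that is within $\xi$
except with probability $\xi$. Let $\rho'$ be the state that equals $\rho$ with probability $\alpha/\max(\alpha,\hat v)$
and is maximally mixed otherwise. If the estimate is good, then $v:=\Tr(H\rho')$ satisfies $|v-\alpha|\le\xi$.

Draw a uniform key. (Doing this on fair coins adds an error that we can make negligible.) The quantum part is
$W\rho'^{\otimes M}W^\dagger$. The classical part uses $t=b$ and consists of:
\begin{itemize}[nosep]
\item the table $(y_e)$ of all entries;
\item a commitment $c$ to the key;
\item for each $e$, a proof $\Pi_e$ about $c$ for the circuit ``the input is a key and its entry $e$ is $y_e$''.
\end{itemize}

\paragraph{The verifier.} Draw $e$ and read $y_e$, rejecting if it is malformed. Run $\Chk_{\gamma/8}$ on $c$ and $\Pi_e$.
Measure the observable $y_e$. Accept if the check passes and the outcome is $+1$.

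\subsection{Proof of Theorem~\ref{thm:quantum}}

\paragraph{Completeness and soundness.} For every key, the average of its entries is
$W\big(\frac1M\sum_jH^{(j)}\big)W^\dagger$. So the honest proof is accepted with probability at least
$\frac{1+\alpha-\xi}2-\xi\ge\frac{1+\alpha}2-\frac\gamma8$.

On a NO instance, fix the classical part. If $\Dec(c)$ is not a key, the verifier accepts with probability at most
$\gamma/8$. Otherwise let $O_e$ be entry $e$ of that key. By Lemma~\ref{lem:check}, given $e$ the verifier accepts with
probability at most $\frac{1+\langle O_e\rangle}2+\frac\gamma8$, whether or not $y_e=O_e$. In both cases the average is at
most $\frac{1+\alpha}2-\frac{3\gamma}8$. The bounds on the size and on the queries are immediate.

\paragraph{The simulator.} Fix $\rho'$. Given the key, the randomness of $c$ and the $\Pi_e$ is independent of the quantum
part. So by Lemma~\ref{lem:sim}, each query to the classical part can be answered exactly from at most one entry of the
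table. We may therefore assume that the adversary holds all $Mn$ qubits and adaptively opens exactly $b$ distinct entries.

For a parameter $v$, the simulator $\mathsf{Sim}_v$ prepares $Mn$ EPR pairs and gives one half of each to the adversary.
For each new entry it draws a uniform unsigned Pauli string $O$ of weight $k$ on qubits that no earlier entry uses. It
measures the transpose of $O$ on its own halves, with outcome $s=\pm1$. It answers $sO$ with probability $(1+v)/2$, and
$-sO$ otherwise.

These measurements commute with the adversary's operations. So the answers $O_1,\dots,O_b$ correspond to the subnormalised
initial state
\begin{equation}\label{eq:omega}
\omega(\vec O)=\kappa(\vec O)\,2^{-Mn}\prod_{i\le b}(I+vO_i),
\end{equation}
where $\kappa$ is the uniform law on sequences of $b$ signed Pauli strings of weight $k$ with disjoint supports.

\paragraph{The real proof.} Fix distinct indices $e_1,\dots,e_b$, and write $\sigma(e_i)=(j_i,u_i)$. Let
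\[\omega'(\vec e,\vec O)=\E\big[\mathbf 1\{y_{e_i}=O_i\text{ for all }i\}\;W\rho'^{\otimes M}W^\dagger\big].\]
Two of the $j_i$ coincide with some probability $\zeta\le b^2/(2M)\le\eps/2$, which does not depend on $\vec e$. Condition
on the $j_i$ being distinct. Then the $u_i$ are independent and uniform. Given all $(j_i,u_i)$, the $b$ entries have law
$\kappa$, because the permutation is uniform and a uniform one-qubit Clifford gate sends each non-identity Pauli matrix to
a uniform signed one.

Now also fix the $b$ entries. Multiply $W$ on the right by a uniform Pauli string that commutes with all
$P^{(j_i)}_{u_i}$. This preserves the conditional law of the key. Averaging over this string removes every Pauli component
of $\rho'^{\otimes M}$ except the products of the $P^{(j_i)}_{u_i}$. These operators act on distinct copies, so the
conditional state is
\[2^{-Mn}\prod_i\big(I+\Tr(\rho'P_{u_i})\,O_i\big).\]
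Averaging over the $u_i$ replaces each coefficient by $v$. Hence $\omega'(\vec e,\vec O)\succeq(1-\zeta)\,\omega(\vec O)$.

For each transcript $(\vec e,\vec O)$, the adversary's actions along it form a completely positive map
$\Phi_{\vec e,\vec O}$. Its output is $\sum\Phi_{\vec e,\vec O}(\omega'(\vec e,\vec O))$ on the real proof, and
$\sum\Phi_{\vec e,\vec O}(\omega(\vec O))$ against $\mathsf{Sim}_v$. Both have trace one, and the first dominates
$1-\zeta$ times the second. So they are within trace distance $\zeta$.

The final simulator is $\mathsf{Sim}_\alpha$. If $\hat v$ is good, it differs from $\mathsf{Sim}_v$ by at most $\xi/2$ in
each of $b$ coins. The total error is at most $\zeta+\xi+b\xi/2<\eps$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:qma}]
$\LH(5,\gamma)$ is QMA-hard for some inverse polynomial $\gamma$ \cite{KSV02}. Under the conjecture we may take constants
$k$ and $\gamma$ instead. Use $r=O(\gamma^{-2})$ independent proofs from Theorem~\ref{thm:quantum}, each with error
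$\eps/r$. Verify them in turn, and compare the number of acceptances with the midpoint of completeness and soundness.
Soundness holds for each proof conditionally on all earlier outcomes, so Azuma's inequality gives the error bounds. Zero
knowledge follows by replacing the proofs by simulators one at a time.
\end{proof}

\section{The quantum marginal problem}\label{sec:marg}

\subsection{From Hamiltonians to marginals}

Start from the Pauli system of Lemma~\ref{lem:pauli}. Let $\mathcal B$ be a multiset of $\poly(n)$ strings in
$\{X,Y,Z\}^n$ that is uniform on every $k$ coordinates. (Low-degree polynomials over a field of characteristic three give
one.) Put $\theta=3^{-k}/2$. Let $J=O(1/\gamma)$ be a multiple of $4\cdot3^k$ with $J\ge8/(\theta\gamma)$.

\paragraph{Sign tables.} We use $2|\mathcal B|$ registers of $n$ qubits. We also use a table of signs $y_e=\pm1$, indexed
by triples $e=(r,u,l)$ of a register $r$, a term $u$ and $l\in[J]$. Let $\bar y(r,u)$ be the average sign over $l$. Let
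$H(y)$ be the average over $e$ of $y_eP^{(r)}_u$.

Call $y$ \emph{admissible} if one can designate half of the registers as \emph{real} and the others as \emph{decoys}, and
choose a Pauli string $R_r$ for each real $r$, so that:
\begin{enumerate}[label=(A\arabic*),nosep]
\item $\bar y(r,u)P_u=\theta R_rP_uR_r$ for all real $r$ and all $u$;
\item the average of $|\bar y(r,u)|$ over all decoys $r$ and all $u$ is at most $\theta(1-\alpha)+2/J$.
\end{enumerate}
Admissible tables exist for every instance. On a NO instance, every admissible $y$ has
\begin{equation}\label{eq:no}
H(y)\preceq\Big(\tfrac12\theta(\alpha-\gamma)+\tfrac12\theta(1-\alpha)+\tfrac1J\Big)I
\preceq\Big(\tfrac\theta2-\tfrac{\theta\gamma}4\Big)I.
\end{equation}

\paragraph{The honest registers.} On a YES instance, put $v_u=\Tr(\rho P_u)$. The average of the $v_u$ is at least
$\alpha$. Assign roles uniformly at random, with $|\mathcal B|$ real registers and one decoy for each element of
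$\mathcal B$.
\begin{itemize}[nosep]
\item A real register holds $R_r\rho R_r$ for a uniform Pauli string $R_r$. The averages $\bar y(r,u)$ are set by (A1).
\item The decoy for $\beta\in\mathcal B$ holds a uniform product eigenstate of the letters of $\beta$. If $\beta$ agrees
with $P_u$ on its support, then $P_u$ has a definite value $s=\pm1$ in this state. We then round $s(1-v_u)/2$ randomly to
a neighbouring multiple of $2/J$, preserving its mean, and take the result as $\bar y(r,u)$. Otherwise $\bar y(r,u)=0$.
\end{itemize}
For each $(r,u)$, the $J$ signs with this average are put in uniformly random order. Each term agrees with a fraction
$3^{-k}$ of $\mathcal B$, so (A2) holds and $y$ is always admissible.

Fix $e=(r,u,l)$. Let $\chi$ be the state of register $r$ on the support of $P_u$, given all these random choices. In both
roles, $\E\chi=2^{-k}I$ and $\E y_e=0$. Moreover
\[\E[y_e\chi\mid r\text{ is real}]=\theta v_u\,2^{-k}P_u,\qquad
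\E[y_e\chi\mid r\text{ is a decoy}]=\theta(1-v_u)\,2^{-k}P_u.\]
The unknown $v_u$ cancels in the average. Store $y_e$ as the $Z$-value of a qubit. Its joint state with the support of
$P_u$ is then exactly
\begin{equation}\label{eq:target}
2^{-k-1}\big(I+\tfrac\theta2\,Z\otimes P_u\big).
\end{equation}

\paragraph{Certifying the table.} Admissibility is an NP property. Take a circuit that checks it, whose input is a witness
together with enough equal copies of $y$ to fill half of the input. Apply (T2). This gives tests of at most $Q$ bits on a
string $\omega$ that contains $y$, the witness and a proof. Every admissible $y$ extends to an $\omega$ that passes all
tests. If the table in $\omega$ is at distance $\Delta$ from the admissible tables, then at least a fraction
$\gamma_1\Delta/2$ of the tests fail.

Commit to each bit of $\omega$ separately, and write a proof for each test. For each $e$, also write a proof $\Pi_e$ that
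the committed bit $e$ of the table equals the sign $y_e$ stored in the clear. Take $t$ to be a constant that is at least
twice the number of queries of $\Chk_{1/2}$ for arity $Q$. All these bits are stored as further qubits.

\paragraph{The instance.} It has three families of sets, repeated so that the families have equal weight.
\begin{enumerate}[nosep]
\item For each $e$: the sign $y_e$ and the support of $P_u^{(r)}$, with the target \eqref{eq:target}.
\item For each test and each outcome of the coins of $\Chk_{1/2}$: the bits read.
\item For each $e$ and each outcome of the coins: the sign $y_e$, and the bits that $\Chk_{1/2}$ would read for either
value of $y_e$.
\end{enumerate}
In the second and third families the target is the output law of the simulator of Lemma~\ref{lem:sim}. In the third, the
simulator is run for a uniform sign $y_e$. The circuits and $t$ have constant size, so these laws can be computed exactly
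by enumeration. Under them the checks always pass, since each circuit is satisfiable. All sets have constant size. On a
YES instance, the state built above has exactly these marginals.

\paragraph{Soundness.} On a NO instance, suppose that some state has average trace distance $\eta$ from the targets. Then
each family has average distance at most $3\eta$. Measure all qubits that store bits. This does not increase the
distances, since the targets are classical on these qubits. Let $y$ be the table in the clear. Let $\omega^*$ be the
decoding of the commitments, and let $y^*$ be the table in it.

In each of the last two families the check rejects with probability at most $3\eta$. By Lemma~\ref{lem:check}, in
expectation $\omega^*$ fails at most a fraction $6\eta$ of the tests, and $\delta(y,y^*)\le6\eta$. So the expected
distance from $y$ to an admissible table is at most $18\eta/\gamma_1$. Changing a fraction $\Delta$ of the signs changes
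$H(y)$ by at most $2\Delta$ in norm. By \eqref{eq:no}, the expectation of $H(y)$ is therefore at most
$\theta/2-\theta\gamma/4+36\eta/\gamma_1$. By the first family it is at least $\theta/2-6\eta$. Hence
$\eta\ge\theta\gamma_1\gamma/168$, which proves the first part of Theorem~\ref{thm:marg}.

\subsection{From marginals to Hamiltonians}

Let $(\sigma_u)$ be an instance of $\Marg(k,\gamma)$, and take $r=\lceil4^k/\gamma^2\rceil$ copies of the qubits. For a
uniform $u$ and a uniform Pauli string $P$ on its set, let $\bar P$ be the average of $P$ over the copies. Take the term
$\frac14(\bar P-\Tr(\sigma_uP))^2$. It acts on at most $rk$ qubits and lies between $0$ and $I$.

On a YES instance, $r$ independent copies of a consistent state have energy at most $1/(4r)\le4^{-k}\gamma^2/4$. On a NO
instance, take any state. Let $\rho$ be the average of its $r$ one-copy marginals, and let $\rho_u$ be the marginal of
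$\rho$ on set $u$. The energy is at least
\[\tfrac14\,\E_{u,P}\big(\Tr((\rho_u-\sigma_u)P)\big)^2\ge\tfrac14\,4^{-k}\,\E_u\|\rho_u-\sigma_u\|_1^2\ge4^{-k}\gamma^2.\]
This completes the proof of Theorem~\ref{thm:marg}. \qed

\section{Related work and credits}\label{sec:related}

\paragraph{Proofs about commitments.} Bivariate secret sharing is due to Ben-Or, Goldwasser and Wigderson \cite{BGW88}.
Its use in proofs follows the MPC-in-the-head paradigm \cite{IKOS07}, which \cite{IW14,HVW22} apply to PCPs. That
composition with an ordinary PCP of proximity preserves zero knowledge is from \cite{GOS25}. Rows and columns of bivariate
polynomials also underlie \cite{ZOGS26,PF26}. We claim little novelty for the ingredients of Lemmas~\ref{lem:sound}
and~\ref{lem:sim}. Combined with the PCP theorem, Theorem~\ref{thm:binary} gives a short proof of the zero-knowledge PCP
theorem of \cite{GOS25} for polynomial query bounds.

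\paragraph{Decoys.} Confusing a prover with irrelevant questions is due to Feige and Kilian \cite{FK00}. The chain-rule
proof of Lemma~\ref{lem:decoy} follows information-theoretic de Finetti theorems \cite{BH13,GK21}. Grouping the tests of a
variable along an expander is a standard form of degree reduction \cite{MR10,DH13}. The folding of a whole proof into the
$q$ queries to its variables, with an alphabet independent of the original one, is new as far as we know.

\paragraph{Quantum proofs.} The secret ordering of tests follows \cite{KPT97}, and random relabelling goes back to
\cite{GMW91}. Hiding a quantum witness under a committed classical key is from \cite{BJSW16,BG20}. The scrambled table
and the cancellation leading to \eqref{eq:target} are new as far as we know. Buhrman, Helsen and Weggemans \cite{BHW24}
remove adaptivity from quantum PCPs with constantly many queries. Their result does not apply to our logarithmic number
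of classical queries. Bafna and Vyas \cite{BV26} study a different classical notion of privacy, also motivated by quantum
PCPs.

\appendix
\section{Necessity of a large alphabet}\label{app:lb}

\begin{proposition}\label{prop:lb}
Let $q,R\ge2$. Suppose that a black-box compiler maps all systems of arity $q$ over an alphabet of size $R$ to
non-adaptive $q$-query verifiers over an alphabet of size $R$, with perfect completeness and perfect zero knowledge
against $\max(q,3)$ queries. Suppose that its verifier and simulator make at most $\tau$ test calls, where $\tau$ does not
depend on the number of tests. Then for every $\eta>0$ there is a system of value at most $R^{1-q}+\eta$ whose compiled
verifier accepts some proof with probability at least $R^{1-q}+R^{-q}$.
\end{proposition}

\begin{proof}
\emph{The system.} Take a $q$-uniform hypergraph on $\ell$ vertices, with more than $\ell\ln R/\eta^2$ edges and no cycle
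through at most $4\tau$ edges. It exists by the usual deletion argument. For shifts $\sigma_{u,j}\in\mathbb Z_R$, let test
$u$ accept an assignment $\pi$ if $\pi(i_j)+\sigma_{u,j}$ is the same for all $j$. By Hoeffding's inequality and a union
bound, some choice $\sigma^*$ gives value at most $R^{1-q}+\eta$. The \emph{planted} shifts are
$\sigma_{u,j}=z_u-\pi(i_j)$, for uniform $z$ and $\pi$. They always give a satisfiable system, and on any $4\tau$ tests
they are uniformly distributed.

\emph{Local laws.} Call a function of $\sigma$ \emph{simple} if it is a linear combination of functions that each depend
on the shifts of at most $2\tau$ tests. The square of a simple function has the same mean under planted and uniform
shifts. So a simple function that vanishes on all satisfiable systems vanishes everywhere.

For a set $V$ of at most $\max(q,3)$ positions, let $\nu_V$ be the law of the simulator's answers on $V$. (Stop the
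simulator with a default output if it exceeds $\tau$ calls.) On satisfiable systems, $\nu_V$ is a marginal of $\nu_{V'}$
whenever $V\subseteq V'$. Also, the verifier never rejects when its answers are drawn from $\nu_V$ for its query set $V$.
Both statements say that certain simple functions vanish. So both hold for $\sigma^*$.

\emph{Rounding.} Call two positions equivalent if the support of their joint law is the graph of a bijection between
their individual supports. By consistency on triples, this is an equivalence relation and the bijections are compatible.
Build a proof by choosing, independently for each class, one of its compatible assignments uniformly.

Suppose that a non-empty query set $V$ meets $k$ classes, which have $R_1\ge\dots\ge R_k$ compatible assignments. Let
$M\ge R_1$ be the size of the support of $\nu_V$. The proof lands in this support, and is then accepted, with probability
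$M/(R_1\cdots R_k)$. There are three cases.
\begin{itemize}[nosep]
\item If $k<q$, this is at least $R^{2-q}$.
\item If $k=q$ and $R_q<R$, it is at least $R^{2-q}/(R-1)$.
\item If $k=q$ and all $R_j=R$, then $M\ge R+1$, since otherwise the positions would be equivalent.
\end{itemize}
In each case the probability is at least $R^{1-q}+R^{-q}$. Averaging over the verifier's coins finishes the proof.
\end{proof}

\section*{AI methodology}
This paper was written by an AI system. Its proofs have not been checked by a human or by a proof assistant.

\begin{thebibliography}{ALMSS98}\small
\bibitem[AAV13]{AAV13} D.~Aharonov, I.~Arad, T.~Vidick. The quantum PCP conjecture. arXiv:1309.7495.
\bibitem[ALMSS98]{ALMSS98} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, M.~Szegedy. Proof verification and the hardness of approximation problems. J.~ACM, 1998.
\bibitem[AS98]{AS98} S.~Arora, S.~Safra. Probabilistic checking of proofs. J.~ACM, 1998.
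\bibitem[BG20]{BG20} A.~Broadbent, A.~B.~Grilo. QMA-hardness of consistency of local density matrices with applications to quantum zero-knowledge. arXiv:1911.07782.
\bibitem[BGHSV06]{BGHSV06} E.~Ben-Sasson, O.~Goldreich, P.~Harsha, M.~Sudan, S.~Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. SIAM J.~Comput., 2006.
\bibitem[BGW88]{BGW88} M.~Ben-Or, S.~Goldwasser, A.~Wigderson. Completeness theorems for non-cryptographic fault-tolerant distributed computation. STOC 1988.
\bibitem[BH13]{BH13} F.~Brand\~ao, A.~Harrow. Quantum de Finetti theorems under local measurements with applications. STOC 2013.
\bibitem[BHW24]{BHW24} H.~Buhrman, J.~Helsen, J.~Weggemans. Quantum PCPs: on adaptivity, multiple provers and reductions to local Hamiltonians. arXiv:2403.04841.
\bibitem[BJSW16]{BJSW16} A.~Broadbent, Z.~Ji, F.~Song, J.~Watrous. Zero-knowledge proof systems for QMA. arXiv:1604.02804.
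\bibitem[BS08]{BS08} E.~Ben-Sasson, M.~Sudan. Short PCPs with polylog query complexity. SIAM J.~Comput., 2008.
\bibitem[BV26]{BV26} M.~Bafna, N.~Vyas. Private PCPs from product expansion. Preprint, 2026.
\bibitem[CM22]{CM22} L.~Chen, R.~Movassagh. Making quantum local verifiers simulable with potential applications to zero-knowledge. arXiv:2209.10798.
\bibitem[DH13]{DH13} I.~Dinur, P.~Harsha. Composition of low-error 2-query PCPs using decodable PCPs. SIAM J.~Comput., 2013.
\bibitem[Din07]{Din07} I.~Dinur. The PCP theorem by gap amplification. J.~ACM, 2007.
\bibitem[FK00]{FK00} U.~Feige, J.~Kilian. Two-prover protocols: low error at affordable rates. SIAM J.~Comput., 2000.
\bibitem[GK21]{GK21} L.~Gavalakis, I.~Kontoyiannis. An information-theoretic proof of a finite de Finetti theorem. Electron.~Commun.~Probab., 2021.
\bibitem[GM20]{GM20} O.~Goldreich, O.~Meir. Bridging a small gap in the gap amplification of assignment testers. In \emph{Computational Complexity and Property Testing}, 2020.
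\bibitem[GMW91]{GMW91} O.~Goldreich, S.~Micali, A.~Wigderson. Proofs that yield nothing but their validity. J.~ACM, 1991.
\bibitem[Gol19]{Gol19} O.~Goldreich. On constructing expanders for any number of vertices. Manuscript, 2019.
\bibitem[GOS25]{GOS25} T.~Gur, J.~O'Connor, N.~Spooner. A zero-knowledge PCP theorem. STOC 2025; arXiv:2411.07972.
\bibitem[HVW22]{HVW22} C.~Hazay, M.~Venkitasubramaniam, M.~Weiss. ZK-PCPs from leakage-resilient secret sharing. J.~Cryptology, 2022.
\bibitem[IKOS07]{IKOS07} Y.~Ishai, E.~Kushilevitz, R.~Ostrovsky, A.~Sahai. Zero-knowledge from secure multiparty computation. STOC 2007.
\bibitem[IW14]{IW14} Y.~Ishai, M.~Weiss. Probabilistically checkable proofs of proximity with zero-knowledge. TCC 2014.
\bibitem[IWY16]{IWY16} Y.~Ishai, M.~Weiss, G.~Yang. Making the best of a leaky situation: zero-knowledge PCPs from leakage-resilient circuits. TCC 2016.
\bibitem[Jus72]{Jus72} J.~Justesen. A class of constructive asymptotically good algebraic codes. IEEE Trans.~Inf.~Theory, 1972.
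\bibitem[KPT97]{KPT97} J.~Kilian, E.~Petrank, G.~Tardos. Probabilistically checkable proofs with zero knowledge. STOC 1997.
\bibitem[KSV02]{KSV02} A.~Kitaev, A.~Shen, M.~Vyalyi. \emph{Classical and Quantum Computation}. AMS, 2002.
\bibitem[Liu06]{Liu06} Y.-K.~Liu. Consistency of local density matrices is QMA-complete. arXiv:quant-ph/0604166.
\bibitem[MR10]{MR10} D.~Moshkovitz, R.~Raz. Two-query PCP with subconstant error. J.~ACM, 2010.
\bibitem[PF26]{PF26} I.~Park, C.~Fan. Zero knowledge for free up to linear query bounds: quasilinear-size constant-query zero-knowledge PCPs. arXiv:2610.29066.
\bibitem[PS94]{PS94} A.~Polishchuk, D.~Spielman. Nearly-linear size holographic proofs. STOC 1994.
\bibitem[RVW02]{RVW02} O.~Reingold, S.~Vadhan, A.~Wigderson. Entropy waves, the zig-zag graph product, and new constant-degree expanders. Ann.~Math., 2002.
\bibitem[ZOGS26]{ZOGS26} H.~Zeilberger, J.~O'Connor, T.~Gur, N.~Spooner. Preprint on quasilinear zero-knowledge PCPs, 2026, as described in \cite{PF26}.
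\end{thebibliography}

\end{document}
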